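\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sO}{\mathcal O}
\newcommand{\sT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bB}{\mathbf B}
\newcommand{\Exc}{\mathbf{Exc}}
\newcommand{\emov}{\varepsilon_{\rm mov}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Tr}{Tr}

\title{Moving Seshadri Constants, and Pluricanonical Maps of Varieties with Large Fundamental Group in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
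\maketitle

\begin{abstract}
Let $X$ be a smooth projective $n$-fold of general type in characteristic $p>0$ with generically large \'etale fundamental group. We prove that $|mK_X|$ is birational for every $m\geq (2n)^{n+2}$, independently of $p$. More precisely, it is very ample away from the curves whose fundamental group has finite image in that of $X$. The same bound holds for multiples of adjoint big line bundles, and it yields Matsusaka's big theorem for varieties with large fundamental group. Along the way we show that moving Seshadri constants become arbitrarily large on \'etale covers in positive characteristic, which answers a question of Di Cerbo and Lombardi.
\end{abstract}

\tableofcontents

\section{Introduction}

Over the complex numbers, the $m$-canonical map of an $n$-fold of general type is birational once $m$ exceeds a bound depending only on $n$. Koll\'ar \cite{Kol93} proved this for varieties with generically large algebraic fundamental group, and the general case is due to Hacon--McKernan, Takayama and Tsuji \cite{HM06,Tak06,Tsu07}. All these proofs rest on vanishing theorems, which fail in characteristic $p>0$. There, uniform bounds are known for surfaces \cite{Eke88}, for smooth minimal threefolds \cite{ZhL22}, and for varieties of maximal Albanese dimension with separable Albanese map \cite{ZhY14}. On the other hand, no uniform $m$ makes $K_X+mL$ free for all ample $L$, even on surfaces \cite{GZZ22}.

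In this paper we obtain uniform bounds in every dimension and every positive characteristic, under Koll\'ar's hypothesis on the fundamental group. Let $\Exc(X)$ be the union of all irreducible curves $C\subset X$, with normalization $C^\nu$, such that $\pi_1^{\text{\'et}}(C^\nu)\to\pi_1^{\text{\'et}}(X)$ has finite image. Our main result reads as follows.

\begin{thm}\label{main}
Let $X$ be a smooth projective variety of dimension $n\geq2$ over an algebraically closed field of characteristic $p>0$, and let $L$ be a big line bundle on $X$.
\begin{enumerate}
\item[(i)] For every $x\notin\bB_-(L)\cup\Exc(X)$ we have $\emov(K_X+L;x)\geq(2n)^{-n-1}$.
\item[(ii)] For $m\geq(2n)^{n+2}$, the system $\big|m(K_X+L)\big|$ is very ample away from $\bB_-(L)\cup\Exc(X)$.
\item[(iii)] If $L$ is also nef and $m\geq n(10n)^n$, then $\big|2K_X+mL\big|$ is very ample away from $\bB_+(L)\cup\Exc(X)$.
\end{enumerate}
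\end{thm}

Here $\emov$ is the moving Seshadri constant, and $\bB_-$, $\bB_+$ are the restricted and augmented base loci. A system is \emph{very ample away from} a set if it separates pairs of points and $1$-jets on its complement. The set $\Exc(X)$ is a countable union of closed sets. We say that the fundamental group is \emph{large} if $\Exc(X)=\emptyset$. It is \emph{generically large} if $\Exc(X)\neq X$ after extending scalars to an uncountable algebraically closed field. The latter property passes to generically finite covers, separable or not, and it may hold when $\Alb(X)=0$.

For the canonical bundle the base loci disappear from the statement.

\begin{cor}\label{canonical}
Let $X$ be as above and of general type. Then $\bB_+(K_X)\subseteq\Exc(X)$, and $|mK_X|$ is very ample away from $\Exc(X)$ for every $m\geq(2n)^{n+2}$. If the fundamental group is generically large, then these systems are birational and $\vol(K_X)\geq2^{-n}$.
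\end{cor}

No minimal model of $X$ is assumed to exist. A second consequence is a version of Matsusaka's big theorem which is uniform in the characteristic.

\begin{cor}\label{matsusaka}
For all $n\geq2$ and $v$ there is an integer $m(n,v)>0$, independent of $p$, with the following property. If $X$ is as above with large fundamental group, and $L$ is ample with $(K_X+L)\cdot L^{n-1}\leq v$, then $m(n,v)L$ is very ample.
\end{cor}

These statements concern $X$ itself, but we deduce them from the positivity of line bundles on its covers. A \emph{tower} $\sT$ is a sequence of connected finite \'etale Galois covers $\pi_i\colon X_i\to X$, each dominating the previous one. We write $\Exc(\sT)$ for the union of the irreducible curves $C\subset X$ such that the irreducible components of the $\pi_i^{-1}(C)$ have bounded degree over $C$.

\begin{thm}\label{virtual}
Let $X$ be as above, $L$ a big line bundle, and $\sT$ a tower. Given integers $N>0$ and $k\geq0$, the following holds for all $i\gg0$.
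\begin{enumerate}
\item[(i)] We have $\emov(\pi_i^*L;y)\geq N$ for every $y\notin\pi_i^{-1}\big(\bB_+(L)\cup\Exc(\sT)\big)$.
\item[(ii)] For every nef line bundle $P$ on $X_i$, the system $\big|K_{X_i}+\pi_i^*L+P\big|$ is very ample and separates $k$-jets away from the same set.
\item[(iii)] If $X$ is of general type, then for every nef $P$ on $X_i$ the system $\big|2K_{X_i}+P\big|$ is very ample and separates $k$-jets away from $\pi_i^{-1}\Exc(\sT)$.
\end{enumerate}
If $\sT$ is induced by multiplication by the powers of a prime $\ell\neq p$ on $\Alb(X)$, then $\Exc(\sT)$ is the union of the curves contracted by the Albanese map.
\end{thm}

Over the complex numbers, the case of the Albanese tower is the content of \cite{DL19}, where it is asked whether the results extend to positive characteristic. For nef and big line bundles on complex varieties with large fundamental group, part (i) was a problem of Hwang, solved in \cite{DD19}. Theorem \ref{main}(ii) should be compared with the theorem of Pareschi and Popa on $|3(K_X+L)|$ for complex varieties of maximal Albanese dimension \cite[Theorem 5.8]{PP11}.

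Koll\'ar passes from a cover back to $X$ by combining vanishing with the multiplicativity of the Euler characteristic. We cannot do so. Instead we descend ideals and base loci, and we apply one numerical criterion (Theorem \ref{criterion}) twice, first on the covers and then on $X$. The criterion measures the volume lost by imposing a singularity at a point. This idea is due to Demailly \cite{Dem93}, and was made algebraic by Ein, Lazarsfeld and Nakamaye \cite{ELN96}. We implement it with the Frobenius roots of \cite{BMS08}. The use of the trace map to generate test ideals and to separate jets follows \cite{Mus13,MS14,Mur18}. Our method does not remove the hypothesis on the fundamental group, and we do not expect the bounds to be close to optimal.

Throughout, the ground field is algebraically closed of characteristic $p>0$, varieties are irreducible, points are closed, and $q=p^e$ denotes a power of $p$.

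\section{Moving Seshadri Constants and Frobenius}

In this section $X$ is any smooth projective variety of dimension $n$.

\subsection{Base Loci and Moving Parts}

We write $\bB(B)$ for the stable base locus of a $\Q$-divisor $B$. Fix an ample divisor $H$. Then $\bB_+(B)=\bB(B-\eta H)$ for all small rational $\eta>0$, and $\bB_-(B)=\bigcup_{a\geq1}\bB(aB+H)$ (\emph{cf}. \cite{ELMNP06}). It follows that $\bB_+(B+B')\subseteq\bB_+(B)\cup\bB_-(B')$. If a finite set misses $\bB_+(B)$, then $B\sim_\Q A+E$ with $A$ ample and with $E$ effective and missing that set.

Let $x\notin\bB(B)$. For sufficiently divisible $m$, we denote by $M_m$ the moving part of $|mB|$ on the normalized blow-up of its base ideal. This blow-up is an isomorphism near $x$, and we identify subvarieties through $x$ with their strict transforms.

\begin{defn}
For $x\notin\bB(B)$ we set
\[
\emov(B;x)=\sup_m\ \inf_{C\ni x}\frac{M_m\cdot C}{m\mult_xC},\qquad
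\delta(B;x)=\sup_m\ \min_{Z\ni x}\frac{M_m^{\dim Z}\cdot Z}{m^{\dim Z}}.
\]
Here $C$ runs over the curves, and $Z$ over the positive-dimensional subvarieties, through $x$.
\end{defn}

The first number is Nakamaye's moving Seshadri constant \cite{Nak03}. For ample $B$ it is the usual Seshadri constant $\varepsilon(B;x)$, and $\delta(B;x)=\min_Z B^{\dim Z}\cdot Z$.

Suppose that one linear system is contained in another, and that both are free at $x$. On a common model their moving parts are nef, and they differ by an effective divisor missing $x$. So the larger system has the larger intersection numbers on all subvarieties through $x$. Hence the quantities under both suprema do not decrease when $m$ is replaced by a multiple. For the same reason $\emov$ is homogeneous, and for $x\notin\bB(B)\cup\bB(B')$ and $s\geq1$ we have
\begin{equation}\label{monotone}
\begin{gathered}
\emov(B+B';x)\geq\emov(B;x)+\emov(B';x),\\
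\delta(B+B';x)\geq\delta(B;x),\qquad \delta(sB;x)\geq s\,\delta(B;x).
\end{gathered}
\end{equation}

We will need three facts about volumes of big divisors on a projective variety of dimension $n$. They hold in any characteristic (\emph{cf}. \cite{Tkg07,LM09}).
\begin{enumerate}
\item[(V1)] $\vol(B)=\lim_m n!\,h^0(mB)/m^n$ for a big Cartier divisor $B$.
\item[(V2)] $\vol(B)=\sup_m M_m^n/m^n$ (Fujita approximation).
\item[(V3)] $\vol(B+B')^{1/n}\geq\vol(B)^{1/n}+\vol(B')^{1/n}$.
\end{enumerate}

Stable base loci descend along covers in the following sense.

\begin{lem}\label{norm}
Let $\pi\colon W'\to W$ be a finite \'etale cover of a projective variety, $G$ a line bundle on $W$, and $w\in W$. If $\pi^*G$ is generated by global sections at every point over $w$, then $w\notin\bB(G)$.
\end{lem}
\begin{proof}
A general section of $\pi^*G$ vanishes at no point over $w$. Its norm is a section of $G^{\otimes\deg\pi}$ that does not vanish at $w$.
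\end{proof}

\subsection{Frobenius Roots}

For an ideal sheaf $\fa$, let $\fa^{[q]}$ be the ideal generated by the $q$-th powers of its local sections. The \emph{Frobenius root} $\fa^{[1/q]}$ is the smallest ideal $J$ with $\fa\subseteq J^{[q]}$. It commutes with localization and completion, hence with \'etale pull-back, and $(\fa^{[p]})^{[1/pq]}=\fa^{[1/q]}$ (\emph{cf}. \cite[\S2]{BMS08}). Let $F$ be the absolute Frobenius. For every Cartier divisor $B$, the trace map restricts to a surjection
\begin{equation}\label{trace}
\Tr\colon F^e_*\big(\fa\otimes\sO_X(K_X+qB)\big)\longrightarrow\fa^{[1/q]}\otimes\sO_X(K_X+B)
\end{equation}
(\emph{cf}. \cite{Mus13}). By looking at monomials in local coordinates, we find
\begin{equation}\label{pigeon}
\fm_x^{(n+k)q}\subseteq\big(\fm_x^{k+1}\big)^{[q]}\qquad\text{for all }k\geq0.
\end{equation}

\subsection{Separation of Jets}

\begin{lem}\label{asymptotic}
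Let $B$ be a Cartier divisor with $B\sim_\Q B_1+E$, where $E$ is an effective $\Q$-divisor. Let $x_1,\dots,x_r\notin\bB_+(B_1)$ be distinct points, and let $t_j$ be positive integers with $\sum_j t_j/\emov(B_1;x_j)<1$. Then for every $m\gg0$ there is an integral divisor $E_m$ with $0\leq E_m\leq mE$ such that
\[
H^0(X,K_X+mB-E_m)\longrightarrow\bigoplus_j\sO_X(K_X+mB-E_m)\otimes\sO_X/\fm_{x_j}^{t_jm}
\]
is surjective.
\end{lem}
\begin{proof}
Let $\mu\colon\widetilde X\to X$ be the normalized blow-up of the base ideal of $|lB_1|$. Choose $l$ so divisible that $\mu$ is an isomorphism near the $x_j$ and $\sum t_j/\varepsilon(M_l/l;x_j)<1$. The fixed part misses the $x_j$, and its negative is $\mu$-ample. As $x_j\notin\bB_+(B_1)$, we can therefore write $\mu^*B_1\sim_\Q A'+E'$ with $A'$ ample and with $E'$ effective, $\Q$-Cartier and missing the $x_j$.

For small rational $\eta>0$ put $A=(1-\eta)M_l/l+\eta A'$. Then $A$ is ample, and $\mu^*B_1\sim_\Q A+E''$ with $E''$ effective and missing the $x_j$. Moreover $\sum t'_j/\varepsilon(A;x_j)<1$ for some rational numbers $t'_j>t_j$. By convexity, $A-\sum t'_jG_j$ is ample on the blow-up of $\widetilde X$ at the $x_j$, where the $G_j$ are the exceptional divisors.

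Fix a sufficiently divisible $m_0$, and write $m=am_0+b$ with $0\leq b<m_0$. By Serre vanishing, for $a\gg0$ the sections of $\mu^*(K_X+bB)+am_0A$ surject onto the direct sum of the quotients by $\fm_{x_j}^{am_0t'_j}$. Also $am_0t'_j\geq t_jm$ for $a\gg0$. Multiplying by an equation of $am_0E''$ gives the lemma, with $E_m=am_0E$.
\end{proof}

\begin{prop}\label{jets}
Let $B$ be a Cartier divisor with $B\sim_\Q B_1+E$, where $E$ is effective. Let $x_1,\dots,x_r\notin\bB_+(B_1)$ be distinct points with $\mult_{x_j}E<1$. If $k_j\geq0$ are integers with
\[
\sum_j\frac{n+k_j}{\emov(B_1;x_j)}<1,
\]
then $|K_X+B|$ simultaneously separates $k_j$-jets at the points $x_j$.
\end{prop}
\begin{proof}
Apply Lemma \ref{asymptotic} with $t_j=n+k_j$ and $m=q\gg0$. A local equation of $E_q$ has order less than $q$ at $x_j$, so it does not lie in $\fm_{x_j}^{[q]}$. By \eqref{trace}, the map
\[
\Tr\colon F^e_*\sO_X(K_X+qB-E_q)\longrightarrow\sO_X(K_X+B)
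\]
is thus surjective near $x_j$. By \eqref{pigeon}, it sends local sections vanishing to order $(n+k_j)q$ at $x_j$ to sections vanishing to order $k_j+1$. The traces of the global sections given by the lemma therefore realize all the required jets.
\end{proof}

In particular, $|K_X+B|$ is very ample on the set of points $x\notin\bB_+(B)$ with $\emov(B;x)>2n$. The same argument generates Frobenius roots.

\begin{lem}\label{generation}
Let $B$ and $B'$ be Cartier divisors, and let $x\notin\bB_+(B')$ satisfy $\emov(B';x)>n$. Let $I$ be an ideal such that, for all $q\gg0$, we have $I=\fa_q^{[1/q]}$ with $\fa_q\otimes\sO_X(qB)$ globally generated. Then $I\otimes\sO_X(K_X+B+B')$ is generated by global sections at $x$.
\end{lem}
\begin{proof}
By Lemma \ref{asymptotic} and \eqref{pigeon}, for $q\gg0$ the sections of $K_X+qB'$ surject onto the quotient by $\fm_x^{[q]}$. By Nakayama's lemma, $F^e_*\sO_X(K_X+qB')$ is generated by global sections at $x$. A direct sum of copies of this sheaf surjects onto $F^e_*\big(\fa_q\otimes\sO_X(K_X+qB+qB')\big)$, and we conclude by \eqref{trace}.
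\end{proof}

\section{A Numerical Criterion}

The next theorem bounds a moving Seshadri constant on $X$ from below. Its first hypothesis only has to be checked on a cover, and the conclusion does not involve the degree of that cover.

\begin{thm}\label{criterion}
Let $X$ be a smooth projective variety of dimension $n\geq2$, $B$ a big Cartier divisor, and $x\notin\bB(B)$. Let $D\geq2$ and $t\geq n$ be integers, and put $B'=(D-1)B-K_X$. Assume the following.
\begin{enumerate}
\item[(a)] There is a connected finite \'etale cover $\pi\colon Y\to X$ such that every $y\in\pi^{-1}(x)$ satisfies $y\notin\bB_+(\pi^*B')$ and $\emov(\pi^*B';y)>n$.
\item[(b)] $\delta(B;x)>nD^{n-2}t^n$.
\end{enumerate}
Then $\emov(B;x)\geq(t-n+1)/D$.
\end{thm}

\begin{proof}
\emph{Step 1: an ideal of small cost.} Put $v=\vol(B)$. By (b) and (V2), we have $v>t^n$. Let $\fa_q$ be the base ideal of the subspace
\[
V_q=H^0\big(X,\sO_X(qB)\otimes\fm_x^{tq}\big)\subseteq H^0(X,qB).
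\]
This subspace has codimension at most $\binom{tq+n-1}{n}$, so it is non-zero for $q\gg0$ by (V1). Since $\fa_q^{[p]}\subseteq\fa_{pq}$, the ideals $\fa_q^{[1/q]}$ increase with $q$. They stabilize to a non-zero ideal $I$. By \eqref{pigeon}, for $q\gg0$ we have
\begin{equation}\label{I}
I\subseteq\fm_x^{t-n+1}\qquad\text{and}\qquad\fa_q\subseteq I^{[q]}\subseteq I^q.
\end{equation}
Let $\nu\colon\widetilde X\to X$ be the normalized blow-up of $I$, and write $I\sO_{\widetilde X}=\sO_{\widetilde X}(-G)$. By \eqref{I}, the space $V_q$ injects into $H^0\big(q(\nu^*B-G)\big)$. Hence $\vol(\nu^*B-G)\geq v-t^n>0$.

Set $a=v^{1/n}$ and $b=(v-t^n)^{1/n}$. By (V3), we have $\vol(D\nu^*B-G)^{1/n}\geq Da-(a-b)$. As $a^{n-1}(a-b)\leq a^n-b^n=t^n$, we obtain
\begin{equation}\label{upper}
\vol(DB)-\vol(D\nu^*B-G)\leq n(Da)^{n-1}(a-b)\leq nD^{n-1}t^n.
\end{equation}

\emph{Step 2: freeness over $x$.} Frobenius roots commute with \'etale pull-back, and $K_Y+\pi^*B+\pi^*B'=D\pi^*B$. So by (a) and Lemma \ref{generation}, the sheaf $\pi^*\big(I\otimes\sO_X(DB)\big)$ is generated by global sections at every point over $x$. The pull-back of $D\nu^*B-G$ to $Y\times_X\widetilde X$ is then free at all points over $x$. By Lemma \ref{norm}, the closed set $\bB(D\nu^*B-G)$ misses $\nu^{-1}(x)$. Since $\nu$ is proper, there is an open neighbourhood $U$ of $x$ such that
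\begin{equation}\label{free}
U\cap\bB(B)=\emptyset\qquad\text{and}\qquad\nu^{-1}(U)\cap\bB(D\nu^*B-G)=\emptyset.
\end{equation}

\emph{Step 3: the point $x$ is isolated in the zero set of $I$.} Suppose that an irreducible component $Z\ni x$ of this set has dimension $d\geq1$. Since $I\neq0$, we have $d\leq n-1$. Choose an irreducible component $T$ of $G$ with $\nu(T)=Z$.

For sufficiently divisible $m$, let $W\to\widetilde X$ be the normalized blow-up of the product of the base ideals of $|mD\nu^*B|$ and $|m(D\nu^*B-G)|$. By \eqref{free}, it is an isomorphism over $\nu^{-1}(U)$, and we still write $T$ for the strict transform. Let $mA$ and $mN$ be the moving parts of the two systems. The $\Q$-divisors $A$ and $N$ are nef. The second system is a subsystem of the first, so $A-N$ is effective. It equals $G$ over $U$, hence $A-N\geq T$. Therefore
\begin{equation}\label{telescope}
A^n-N^n=\sum_{j=0}^{n-1}(A-N)\cdot A^j\cdot N^{n-1-j}\geq T\cdot A^d\cdot N^{n-1-d}.
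\end{equation}

Now $mA$ is the pull-back of the moving part $M_{mD}$ of $|mDB|$. Thus $A|_T$ is pulled back from the strict transform of $Z$ on the model where $M_{mD}$ lives. On the generic fibre of $T\to Z$, which has dimension $n-1-d$, the class $N$ agrees with the ample Cartier class $-G$. Its degree there is at least one. The projection formula gives
\[
T\cdot A^d\cdot N^{n-1-d}\geq\frac{M_{mD}^d\cdot Z}{m^d}=D^d\,\frac{M_{mD}^d\cdot Z}{(mD)^d}.
\]
Let $m\to\infty$ through factorials. By (V2) and \eqref{telescope},
\[
\vol(DB)-\vol(D\nu^*B-G)\geq D^d\,\delta(B;x)\geq D\,\delta(B;x).
\]
Together with (b), this contradicts \eqref{upper}.

\emph{Step 4: conclusion.} Fix $m$ such that both systems of Step 3 are free over $U$, and let $C\ni x$ be a curve. By Step 3, the ideal $I$ does not vanish identically on $C$. So some section of $m(D\nu^*B-G)$ does not vanish identically on the strict transform of $C$. View it as a section of $mDB$. It lies in the integral closure of $I^m$, so by \eqref{I} it vanishes to order at least $(t-n+1)m$ at $x$. As $|mDB|$ is free at $x$, we get
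\[
M_{mD}\cdot C\geq(t-n+1)\,m\,\mult_xC.
\]
Since $m$ does not depend on $C$, the theorem follows.
\end{proof}

\section{Varieties with Large Fundamental Group}

We now prove the statements of the Introduction. We fix a smooth projective variety $X$ of dimension $n\geq2$ and a very ample divisor $H$ on it. Degrees of curves on a cover are computed with the pull-back of $H$.

\subsection{Curves of Bounded Degree in a Tower}

The following lemma is standard (\emph{cf}. \cite{Kol93,BM22} for similar statements).

\begin{lem}\label{curves}
Let $\sT=\{\pi_i\colon X_i\to X\}$ be a tower and let $c>0$. There is a closed set $Z_c\subseteq\Exc(\sT)$ such that, for all $i\gg0$, every curve of degree at most $c$ in $X_i$ lies over $Z_c$.
\end{lem}
\begin{proof}
Consider the Chow variety of effective one-cycles of degree at most $c$ on $X$. Let $S_i$ be the set of those cycles which are push-forwards of effective cycles on $X_i$. The corresponding Chow variety of $X_i$ is proper, and push-forward commutes with specialization. So $S_i$ is closed. The $S_i$ decrease, hence they equal a fixed closed set $S$ for $i\gg0$.

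Let $Z_c$ be the union of the supports of the cycles in $S$. This is a closed set, and for $i\gg0$ it contains the image of every curve of degree at most $c$ in $X_i$. If $C$ is a component of a cycle in $S$, then for every $i$ some component of $\pi_i^{-1}(C)$ has degree at most $c$ over $C$. All the components are conjugate, so $C\subseteq\Exc(\sT)$.
\end{proof}

Note that $\Exc(\sT)$ is the union of the sets $Z_c$ for $c=1,2,\dots$. Since $\pi_1^{\text{\'et}}(X)$ is topologically finitely generated, there is a tower which is cofinal among all connected \'etale covers. For this tower $\Exc(\sT)=\Exc(X)$, and for every tower $\Exc(X)\subseteq\Exc(\sT)$.

\subsection{Growth of Seshadri Constants on Covers}

\begin{prop}\label{growth}
There is a constant $\gamma>0$, depending only on $(X,H)$, with the following property. Let $\pi\colon Y\to X$ be a connected finite \'etale cover, and let $c$ be the least degree of a curve through a point $y\in Y$. Then
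\[
\varepsilon(\pi^*H;y)\geq\gamma\,c^{1/n}.
\]
\end{prop}
\begin{proof}
The pull-backs of the members of $|H|$ through $\pi(y)$ have finite base locus. This gives $\varepsilon(\pi^*H;y)\geq1$. Also, cutting a $d$-dimensional subvariety $Z\ni y$ with $d-1$ general such divisors produces a curve through $y$ of degree at most $(\pi^*H)^d\cdot Z$. Hence $\delta(\pi^*H;y)=c$.

Choose $D\geq2$ such that $(D-n-2)H-K_X$ is ample. Then $(D-1)\pi^*H-K_Y$ is ample, with Seshadri constant at least $n+1$ at $y$. We apply Theorem \ref{criterion} to $Y$, with $B=\pi^*H$ and with the trivial cover in (a). It gives $\varepsilon(\pi^*H;y)\geq(t-n+1)/D$ for every integer $t\geq n$ with $nD^{n-2}t^n<c$. Together with $\varepsilon(\pi^*H;y)\geq1$, this proves the proposition.
\end{proof}

\begin{cor}\label{ample}
Let $A$ be an ample $\Q$-divisor on $X$, let $\sT$ be a tower, and let $N>0$. For all $i\gg0$, we have $\varepsilon(\pi_i^*A;y)>N$ at every $y\notin\pi_i^{-1}\Exc(\sT)$.
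\end{cor}
\begin{proof}
Choose $\eta>0$ with $A-\eta H$ ample, and $c$ with $\eta\gamma c^{1/n}>N$. Then apply Lemma \ref{curves} and Proposition \ref{growth}.
\end{proof}

In view of \eqref{monotone}, this has the following consequence.
\begin{equation}\label{automatic}
\text{\emph{Hypothesis} (a) \emph{of Theorem \ref{criterion} holds whenever} }x\notin\bB_+(B')\cup\Exc(X).
\end{equation}

\subsection{Descent to the Base}

It remains to verify hypothesis (b) on $X$. For a big line bundle the number $\delta$ can be arbitrarily small. The next proposition shows that this does not happen for adjoint bundles away from $\Exc(X)$.

\begin{prop}\label{descent}
Let $L$ be a big line bundle and $x\notin\bB_-(L)\cup\Exc(X)$. Then
\[
x\notin\bB_+(K_X+L)\qquad\text{and}\qquad\delta(K_X+L;x)\geq1.
\]
\end{prop}
\begin{proof}
Choose an integer $b>0$ with $bL\sim_\Q2H+E_0$ and $E_0$ effective. For every $a\geq1$ there is an effective $E_a\sim_\Q aL+H$ missing $x$, and $(a+b)L\sim_\Q H+E_a+E_0$. Taking $a$ large, we get
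\[
L\sim_\Q A+E,\qquad A\text{ ample},\quad E\text{ effective},\quad\mult_xE<1.
\]
By Corollary \ref{ample}, there is a Galois \'etale cover $\pi\colon Y\to X$ with $\varepsilon(\pi^*A;y)>n+1$ for all $y$ over $x$. Put $P=K_X+L$. By Proposition \ref{jets}, the system $|\pi^*P|$ separates $1$-jets at these points.

The base ideal of $|\pi^*P|$ is Galois invariant. It is therefore the pull-back of an ideal on $X$, which is trivial at $x$. Let $\mu\colon\widetilde X\to X$ be the normalized blow-up of this ideal, with exceptional Cartier divisor $G$. Put $M=\mu^*P-G$. The pull-back of $M$ to $Y\times_X\widetilde X$ is free, and the morphism it defines is unramified at the points over $x$. Hence $M^{\dim Z}\cdot Z>0$ for every subvariety $Z\ni x$. Since $M$ is a Cartier divisor on $\widetilde X$, these numbers are at least one. By Lemma \ref{norm}, some multiple $mM$ is free. So $|mM|$ is a subsystem of $|mP|$ which is free at $x$, and $\delta(P;x)\geq1$.

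Finally, a high multiple of $M$ defines a birational morphism $g$ onto a normal projective variety. It contracts no curve through $x$, so it is an isomorphism over a neighbourhood of $g(x)$ by Zariski's main theorem. A sufficiently positive twist of $g_*\sO_{\widetilde X}(-\mu^*H)$ is globally generated. Hence, for some $m>0$, the divisor $mM-\mu^*H$ has a section not vanishing at $x$. So does $mP-H$, and $x\notin\bB_+(P)$.
\end{proof}

\begin{cor}\label{baselocus}
We have $\bB_-(K_X)\subseteq\Exc(X)$. If $K_X$ is big, then $\bB_+(K_X)\subseteq\Exc(X)$.
\end{cor}
\begin{proof}
Let $x\notin\Exc(X)$. We show by induction that $x\notin\bB_+(aK_X+H)$ for all $a\geq0$. This is clear for $a=0$, and the inductive step is Proposition \ref{descent} with $L=aK_X+H$. Hence $x\notin\bB_-(K_X)$. If $K_X$ is big, Proposition \ref{descent} now applies to $L=K_X$ and gives $x\notin\bB_+(2K_X)$.
\end{proof}

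\subsection{Very Ampleness of Adjoint Systems}

\begin{proof}[Proof of Theorem \ref{main}]
Put $P=K_X+L$ and $s=2^{n-2}n^{n+1}+1$, and let $x\notin\bB_-(L)\cup\Exc(X)$. By Proposition \ref{descent} and \eqref{monotone}, we have $x\notin\bB_+(P)$ and $\delta(sP;x)\geq s$. We apply Theorem \ref{criterion} with $B=sP$, $D=2$ and $t=n$. Hypothesis (b) holds by the choice of $s$. Here $B'=(s-1)P+L$, so $x\notin\bB_+(B')$, and (a) holds by \eqref{automatic}. We obtain
\begin{equation}\label{bound}
\emov(K_X+L;x)\geq\frac1{2s}\geq(2n)^{-n-1}.
\end{equation}
This proves (i).

For (ii), write $mP=K_X+B$ with $B=(m-2)P+(P+L)$. Neither summand has $x$ in its augmented base locus. If $m\geq(2n)^{n+2}$, then $m-2>4ns$. So $\emov(B;x)>2n$ by \eqref{monotone} and \eqref{bound}, and Proposition \ref{jets} applies.

For (iii), let $L$ be nef and $x\notin\bB_+(L)\cup\Exc(X)$. Write $L\sim_\Q A+E$ with $A$ ample and with $E$ effective and missing $x$. For a $d$-dimensional subvariety $Z\ni x$ we have $L^d\cdot Z\geq A^d\cdot Z>0$, so $L^d\cdot Z\geq1$. The decompositions
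\[
L\sim_\Q\big((1-\eta)L+\eta A\big)+\eta E,\qquad\eta\to0,
\]
then give $\delta(L;x)\geq1$. Since $x\notin\bB_+(K_X+L)$, we have $x\notin\bB_+(K_X+mL)$, and $\delta(K_X+mL;x)\geq m-1$ by \eqref{monotone}. For $m\geq n(10n)^n$, this exceeds $n2^{n-2}(5n)^n$. We apply Theorem \ref{criterion} with $B=K_X+mL$, $D=2$ and $t=5n$. Now $B'=mL$, so (a) holds by \eqref{automatic}. We get $\emov(K_X+mL;x)\geq(4n+1)/2>2n$, and we conclude by Proposition \ref{jets}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{canonical}]
The inclusion of base loci is Corollary \ref{baselocus}. Let $x\notin\Exc(X)$. Then \eqref{bound} with $L=K_X$ gives $\emov(K_X;x)\geq1/(4s)$. For $m\geq(2n)^{n+2}$ we have
\[
m-1>2^{n+1}n^{n+2}+8n=8ns,
\]
so $\emov\big((m-1)K_X;x\big)>2n$. Very ampleness away from $\Exc(X)$ follows from Proposition \ref{jets}.

Birationality and volume are unchanged by extension of the ground field. So for the last assertion we may assume that the field is uncountable, and that $\Exc(X)$ is a countable union of proper closed sets. The $m$-canonical map is then unramified and injective on very general points, hence birational. Moreover $\vol(2K_X)\geq\delta(2K_X;x)\geq1$ by Proposition \ref{descent}.
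\end{proof}

\begin{proof}[Proof of Corollary \ref{matsusaka}]
Put $m=(2n)^{n+2}$. By Theorem \ref{main}(ii), the divisor $H'=m(K_X+L)$ is very ample. Since $L^n\geq1$, the Khovanskii--Teissier inequality gives
\[
(H')^n\leq(H'\cdot L^{n-1})^n\leq(mv)^n.
\]
After a general projection, $H'$ embeds $X$ in $\mathbb P^{2n+1}$. Smooth, geometrically irreducible $n$-folds of bounded degree in $\mathbb P^{2n+1}$ are parametrized by a scheme of finite type over $\Z$ (\emph{cf}. \cite{Kle71}). The locus in this scheme over which $\sO(1)\otimes\omega^{-m}$ is ample on the fibres is open, hence quasi-compact. So a fixed power of this bundle is very ample on all those fibres. On $X$ the bundle is $H'-mK_X=mL$, and the corollary follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{virtual}]
Choose an ample $\Q$-divisor $A$ with $\bB(L-A)=\bB_+(L)$. By Corollary \ref{ample}, for $i\gg0$ we have
\[
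\varepsilon(\pi_i^*A;y)>\max\{N,\,2n,\,n+k\}\qquad\text{for all }y\notin\pi_i^{-1}\Exc(\sT).
\]
Let $P$ be nef, and suppose that $y$ does not lie over $\bB_+(L)$ either. Then $y\notin\bB_+(\pi_i^*L+P)$, and \eqref{monotone} gives
\[
\emov(\pi_i^*L+P;y)\geq\varepsilon(\pi_i^*A+P;y)\geq\varepsilon(\pi_i^*A;y).
\]
This proves (i), and (ii) follows from Proposition \ref{jets}. Part (iii) is the case $L=K_X$, because $\bB_+(K_X)\subseteq\Exc(X)\subseteq\Exc(\sT)$ by Corollary \ref{baselocus}.

Finally, let $\alpha\colon X\to\Alb(X)$ be the Albanese map, and let $\sT$ be induced by multiplication by $\ell^i$. Write $\alpha_i\colon X_i\to\Alb(X)$ for the induced maps, and fix an ample divisor $\Theta$ on $\Alb(X)$. The covers split over every curve contracted by $\alpha$. Suppose that $C$ is not contracted, and let $C_i$ be a component of $\pi_i^{-1}(C)$. Then
\[
\deg(C_i/C)\,(\alpha^*\Theta\cdot C)=\ell^{2i}\,(\alpha_i^*\Theta\cdot C_i)\geq\ell^{2i},
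\]
so the degrees $\deg(C_i/C)$ are unbounded. This identifies $\Exc(\sT)$.
\end{proof}

\begin{thebibliography}{ELMNP06}

\bibitem[BMS08]{BMS08} M. Blickle, M. Musta\c t\u a, K. E. Smith, Discreteness and rationality of $F$-thresholds, \emph{Michigan Math. J.} 57 (2008).

\bibitem[BM22]{BM22} Y. Brunebarbe, M. Maculan, Counting integral points of bounded height on varieties with large fundamental group, arXiv:2205.05436.

\bibitem[Dem93]{Dem93} J.-P. Demailly, A numerical criterion for very ample line bundles, \emph{J. Differential Geom.} 37 (1993).

\bibitem[DD19]{DD19} G. Di Cerbo, L. F. Di Cerbo, On Seshadri constants of varieties with large fundamental group, arXiv:1411.1033.

\bibitem[DL19]{DL19} L. F. Di Cerbo, L. Lombardi, Moving Seshadri constants, and coverings of varieties of maximal Albanese dimension, arXiv preprint, February 2019.

\bibitem[ELMNP06]{ELMNP06} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye, M. Popa, Asymptotic invariants of base loci, \emph{Ann. Inst. Fourier} 56 (2006).

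\bibitem[ELN96]{ELN96} L. Ein, R. Lazarsfeld, M. Nakamaye, Zero-estimates, intersection theory, and a theorem of Demailly, in \emph{Higher-dimensional complex varieties (Trento, 1994)}, de Gruyter, 1996.

\bibitem[Eke88]{Eke88} T. Ekedahl, Canonical models of surfaces of general type in positive characteristic, \emph{Publ. Math. IH\'ES} 67 (1988).

\bibitem[GZZ22]{GZZ22} Y. Gu, L. Zhang, Y. Zhang, Counterexamples to Fujita's conjecture on surfaces in positive characteristic, \emph{Adv. Math.} 400 (2022).

\bibitem[HM06]{HM06} C. Hacon, J. McKernan, Boundedness of pluricanonical maps of varieties of general type, \emph{Invent. Math.} 166 (2006).

\bibitem[Kle71]{Kle71} S. Kleiman, Les th\'eor\`emes de finitude pour le foncteur de Picard, SGA 6, Expos\'e XIII, Lecture Notes in Math. 225, Springer, 1971.

\bibitem[Kol93]{Kol93} J. Koll\'ar, Shafarevich maps and plurigenera of algebraic varieties, \emph{Invent. Math.} 113 (1993).

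\bibitem[LM09]{LM09} R. Lazarsfeld, M. Musta\c t\u a, Convex bodies associated to linear series, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).

\bibitem[Mur18]{Mur18} T. Murayama, Frobenius--Seshadri constants and characterizations of projective space, \emph{Math. Res. Lett.} 25 (2018).

\bibitem[Mus13]{Mus13} M. Musta\c t\u a, The non-nef locus in positive characteristic, in \emph{A celebration of algebraic geometry}, Clay Math. Proc. 18, 2013.

\bibitem[MS14]{MS14} M. Musta\c t\u a, K. Schwede, A Frobenius variant of Seshadri constants, \emph{Math. Ann.} 358 (2014).

\bibitem[Nak03]{Nak03} M. Nakamaye, Base loci of linear series are numerically determined, \emph{Trans. Amer. Math. Soc.} 355 (2003).

\bibitem[PP11]{PP11} G. Pareschi, M. Popa, Regularity on abelian varieties III: relationship with generic vanishing and applications, in \emph{Grassmannians, moduli spaces and vector bundles}, Clay Math. Proc. 14, 2011.

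\bibitem[Tkg07]{Tkg07} S. Takagi, Fujita's approximation theorem in positive characteristics, \emph{J. Math. Kyoto Univ.} 47 (2007).

\bibitem[Tak06]{Tak06} S. Takayama, Pluricanonical systems on algebraic varieties of general type, \emph{Invent. Math.} 165 (2006).

\bibitem[Tsu07]{Tsu07} H. Tsuji, Pluricanonical systems of projective varieties of general type II, \emph{Osaka J. Math.} 44 (2007).

\bibitem[ZhL22]{ZhL22} L. Zhang, Frobenius stable pluricanonical systems on threefolds of general type in positive characteristic, \emph{Algebra Number Theory} 16 (2022).

\bibitem[ZhY14]{ZhY14} Y. Zhang, Pluri-canonical maps of varieties of maximal Albanese dimension in positive characteristic, \emph{J. Algebra} 409 (2014).

\end{thebibliography}

\end{document}
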